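\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Leb}{\operatorname{Leb}}

\begin{document}

\title[Increasing subsequences of a random walk]{The limit law of the longest increasing subsequence of a random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L_n$ be the length of the longest weakly increasing subsequence of the first $n$ positions of a centered random walk. Simulations have led to the conjecture that $L_n/\E[L_n]$ has a universal limit law when the steps have finite variance, and to the suggestion that this law is of Gumbel type. We prove the conjecture, for every step distribution in the domain of attraction of the normal law, and we identify the limit. It is not a Gumbel law but that of $\sqrt{2/\pi}\,\max_{t\le 1}|B_t|$, where $B$ is a standard Brownian motion. More precisely, $L_n$ is asymptotic in probability to a deterministic, slowly varying multiple of the largest rise of the walk. We also obtain the convergence of all moments, the joint limit with the longest decreasing subsequence, and the asymptotic equidistribution of the values along any longest increasing subsequence.
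\end{abstract}

\maketitle

\section{Introduction}

A subsequence $s_{i_1},\dots,s_{i_k}$, $i_1<\dots<i_k$, of a real sequence is \emph{increasing} if $s_{i_1}\le\dots\le s_{i_k}$. Let $S_i=\xi_1+\dots+\xi_i$, $i\ge0$, be a random walk with independent, identically distributed real steps, and let $L_n$ be the greatest length of an increasing subsequence of $S_0,\dots,S_{n-1}$. Our subject is the asymptotic distribution of $L_n$.

We suppose throughout that $\xi_1$ is not constant, that $\E[\xi_1]=0$, and that $r\mapsto\E[\xi_1^2;\,|\xi_1|\le r]$ is slowly varying at infinity. There is then a function $\nu:(0,\infty)\to\mathbb N$, regularly varying with index $2$, such that
\begin{equation}\label{donsker}
\big(r^{-1}S_{\lfloor t\nu(r)\rfloor}\big)_{t\ge0}\Longrightarrow (B_t)_{t\ge0},\qquad r\to\infty,
\end{equation}
where $B$ is a standard Brownian motion (see \cite[Section XVII.5]{Feller} and \cite[Chapter 16]{Kallenberg}). If the steps have finite variance $\sigma^2$, one may take $\nu(r)=\lceil r^2/\sigma^2\rceil$. The step distribution may be lattice, absolutely continuous, or neither.

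For a sequence of independent uniform random variables, the longest increasing subsequence is concentrated and has Tracy--Widom fluctuations \cite{BDJ}. The literature on random walks contains the following.
\begin{itemize}
\item Angel, Balka and Peres \cite{ABP} proved that $c\sqrt n\le\E[L_n]\le n^{1/2+o(1)}$ when the variance is finite, and that $\E[L_n]\ge c\sqrt n\log n$ for the simple random walk.
\item Pemantle and Peres \cite{PP} showed that the exponent exceeds $\frac12$ for certain walks with very heavy tails.
\item The simulations of Mendon\c{c}a \cite{M17} led to the conjecture that, for steps with finite variance, $L_n/\E[L_n]$ has a nondegenerate limit law that does not depend on the step distribution. This was tested further in \cite{BSH,MSH}. The authors of \cite{MSH} record that the law is unknown and tentatively propose a Gumbel law. Recent numerical work appears in \cite{MF,M26}.
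\end{itemize}
We know of no limit theorem for $L_n$ in the literature for any walk satisfying \eqref{donsker}, even the simple random walk. We prove that for all of them, and all $z>0$,
\begin{equation}\label{law}
\begin{split}
\lim_{n\to\infty}\P\{L_n\le z\,\E[L_n]\}
&=\P\Big\{\sqrt{2/\pi}\,\max_{t\le1}|B_t|\le z\Big\}\\
&=\frac4\pi\sum_{k\ge0}\frac{(-1)^k}{2k+1}\exp\Big(-\frac{(2k+1)^2\pi}{4z^2}\Big).
\end{split}
\end{equation}
We also show that $\E[L_n]$ is regularly varying with index $\frac12$. We do not determine the slowly varying factor, and the proof needs no knowledge of it.

The method has a loose parallel in the work of Evans and Ouaki \cite{EO}, which continues \cite{AE}. They cut a L\'evy path at its contact set with its Lipschitz minorant. The contact times depend on the future, but they can be approached through first passage times, and the path regenerates at them in both space and time. A longest increasing subsequence is also a contact set, between the walk and a nondecreasing staircase chosen with knowledge of the whole path. We trade its contact times for first passage times that precede them, and so obtain independent pieces. This is the mechanism of Lemma~\ref{L:upper}, Proposition~\ref{P:regular} and Lemma~\ref{L:ascent}; its simplest instance is a tail inequality from \cite{ABP}. No theorem of \cite{EO} is invoked.

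We also use three familiar devices: superadditivity as in \cite{Hammersley}, a block argument of the kind used in first passage percolation \cite{Kesten}, and the choice of a scale at which a monotone quantity is nearly constant, as in stochastic homogenization \cite{AKM}.

The rest of the paper is arranged as follows.

In Section~\ref{S:limit} we introduce the expected number $h(r)$ of terms per unit height that can be collected while the walk first climbs to level $r$. Granting that $h$ is slowly varying, we show that the longest increasing subsequence in any box is asymptotically $h$ times the largest rise in that box. This gives \eqref{law}.

Slow variation is the main difficulty. A crude growth bound shows that $h$ is nearly constant around most scales, but we need this at every scale. In Section~\ref{S:boxes} we find, below any given scale, a range of heights for which the longest increasing subsequence in a box is essentially a deterministic function of the time that the walk spends there.

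In Section~\ref{S:slow} we couple two walks, rescaled differently, to the same Brownian path. The description from Section~\ref{S:boxes} applies to both, so a good staircase for one is equally good for the other. Slow variation follows.

The last two sections are auxiliary, and they use no result from the earlier ones. Section~\ref{S:occupation} concerns occupation times along staircases, and Section~\ref{S:regeneration} contains two consequences of the strong Markov property.

\section{The limit law}\label{S:limit}

\begin{notation}
A \emph{box} is a product $I\times J$ of an interval of times and an interval of heights. Only the integers in $I$ matter. Write $L(I,J)$ for the greatest length of an increasing subsequence with times in $I$ and values in $J$. Put
\[
U(I,J):=\max\{\Leb([S_i,S_j]\cap J): i,j\in I,\ i\le j,\ S_i\le S_j\},
\]
with $\max\emptyset=0$. Set $U_n:=U([0,n),\mathbb R)$ and $\lambda_n:=\E[L_n]$. Choose $r_n$ with $\nu(r_n)\sim n$. Under $\P_z$ the walk starts at $z$. The letters $c,C$ denote positive constants depending only on the step distribution.
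\end{notation}

\begin{defn}
The \emph{ascent} of height $r$ from time $i$ is the box $[i,j)\times[S_i,S_i+r)$, where $j$ is the first time after $i$ with $S_j\ge S_i+r$. Its \emph{yield} is the value of $L$ on this box. For $i=0$, write $\tau_r$ for $j$ and $G(r)$ for the yield, and put
\[
h(r):=\E[G(r)]/r.
\]
\end{defn}

\begin{remark}\label{R:basic}
(i) By the Skorokhod representation we may suppose that \eqref{donsker} holds almost surely, locally uniformly, along any given sequence. For fixed $T$, the largest step before time $T\nu(r)$ is then $o(r)$. Since Brownian local time is bounded on $[0,T]$, the rescaled occupation times of boxes converge as well, uniformly over all boxes in that time range.

(ii) Suppose that the walk oscillates by at most $d$ between consecutive times of some grid. Let $i<j$, $S_i\le y$ and $S_j\ge y'>y+d$. Take the last time in $[i,j]$ at which the walk is at most $y$, and let $i'$ be the first grid time strictly after it. Then $i'<j$ and $y<S_{i'}\le y+d$. Hence every ascent from $i'$ of height at most $y'-y-d$ lies in $[i,j)\times[y,y')$.
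\end{remark}

\begin{thm}\label{T:main}
The function $h$ is slowly varying, and for every $T>0$,
\[
\frac1{rh(r)}\sup_{I\subseteq[0,T\nu(r)),\,J}\big|L(I,J)-h(r)U(I,J)\big|\longrightarrow0
\]
in probability as $r\to\infty$.
\end{thm}

\begin{proof}
Slow variation is Theorem~\ref{T:slow} below. Combined with Lemma~\ref{L:ascent}, it shows that $\P\{G(r)<(1-\delta)rh(r)\}\to0$ for every $\delta>0$. As $G(r)/(rh(r))$ is nonnegative with mean one, it converges to $1$ in $L^1$. Thus for each $u>0$,
\begin{equation}\label{lln}
G(ur)/(rh(r))\longrightarrow u\quad\text{in probability.}
\end{equation}

Fix $\delta>0$. Choose a time grid in $[0,T\nu(r)]$ with a bounded number of points, and a constant $M$, so that with probability at least $1-\delta$ the walk oscillates by at most $\delta r$ between grid times and by at most $Mr$ overall. Apply \eqref{lln} to the ascents from grid times whose heights are multiples of $\delta r$ not exceeding $Mr$. By Remark~\ref{R:basic}(ii), and because $\delta$ is arbitrary, for each $\eps>0$ we have with probability tending to one
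\begin{equation}\label{lower}
L([i,j),[y,y'))\ge h(r)(y'-y-\eps r)
\end{equation}
whenever $i\le j\le T\nu(r)$ and $S_i\le y\le y'\le S_j$. This is the lower bound.

For the upper bound it suffices to show that, with probability tending to one, every increasing subsequence with $k$ terms, first time $i$ and last time $j<T\nu(r)$ satisfies
\begin{equation}\label{upper}
k\le h(r)(S_j-S_i+4\eps r).
\end{equation}
By the strong Markov property we may prove this instead for the $T\nu(r)$ steps that follow $\tau_{Mr}$, where $M$ is any constant. If $M$ is large, then with probability as close to one as we please the walk stays in $(0,2Mr)$ during those steps. Since $\tau_{2Mr}/\nu(r)$ is tight, \eqref{lower} is available up to time $\tau_{2Mr}$. Use it to extend the given subsequence backwards through $[0,i)\times[0,S_i)$ and forwards through $[j,\tau_{2Mr})\times[S_j,2Mr)$. We obtain
\[
G(2Mr)\ge k-1+h(r)\big(2Mr-(S_j-S_i)-2\eps r\big).
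\]
Now \eqref{upper} follows from \eqref{lln}, because $rh(r)\to\infty$ by Lemma~\ref{L:tails}.
\end{proof}

\begin{cor}\label{C:law}
As $n\to\infty$ the following hold.
\begin{itemize}
\item[(i)] $L_n/(h(r_n)U_n)\to1$ in probability, and $\E[L_n]\sim\sqrt{\pi/2}\,r_nh(r_n)$.
\item[(ii)] $L_n/\E[L_n]$ converges to $\sqrt{2/\pi}\max_{t\le1}|B_t|$ in distribution and with all moments.
\item[(iii)] If $L_n^\downarrow$ is the length of the longest decreasing subsequence, then
\[
\Big(\frac{L_n}{\E[L_n]},\frac{L^\downarrow_n}{\E[L^\downarrow_n]}\Big)\Longrightarrow\sqrt{\frac2\pi}\Big(\max_{s\le t\le1}(B_t-B_s),\ \max_{s\le t\le1}(B_s-B_t)\Big).
\]
\item[(iv)] Uniformly over the longest increasing subsequences $S_{i_1},\dots,S_{i_{L_n}}$,
\[
\max_{k\le L_n}\Big|\frac{S_{i_k}-S_{i_1}}{U_n}-\frac k{L_n}\Big|\longrightarrow0\quad\text{in probability.}
\]
\end{itemize}
\end{cor}

\begin{proof}
By \eqref{donsker}, $U_n/r_n$ converges in distribution to $\max_{s\le t\le1}(B_t-B_s)$. By L\'evy's theorem this has the law of $\max_{t\le1}|B_t|$, which is positive and has mean $\sqrt{\pi/2}$. Lemma~\ref{L:tails} shows that every moment of $L_n/(r_nh(r_n))$ is bounded. So Theorem~\ref{T:main} gives (i) and (ii), and applying it to $-S$ as well gives (iii). For (iv), apply \eqref{upper} to the first $k$ terms and to the last $L_n-k+1$ terms, and use (i) together with $S_{i_{L_n}}-S_{i_1}\le U_n$.
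\end{proof}

\begin{remark}
The series in \eqref{law} is the classical formula for the law of $\max_{t\le1}|B_t|$. This law is carried by a half-line, so no affine normalization of $L_n$ has a Gumbel limit. Its second moment is twice Catalan's constant $\mathsf G$, and so
\[
\operatorname{Var}(L_n)/\E[L_n]^2\longrightarrow4\mathsf G/\pi-1=0.166\ldots.
\]
For $10^4$ Gaussian walks with $n=10^8$, the sample mean $69946$ and sample variance $8.399\times10^8$ reported in \cite{MSH} give the ratio $0.172$.
\end{remark}

\section{Boxes at an intermediate scale}\label{S:boxes}

\begin{notation}\label{N:load}
Put
\[
N(I,J):=\#\{i\in I:S_i\in J\},\qquad a(I,J):=\frac{N(I,J)}{\nu(|J|)},\qquad \ell(I,J):=|J|\,a(I,J).
\]
We call $a(I,J)$ the \emph{load} of the box. The quantity $\ell(I,J)$ plays the part of the local time averaged over $J$. Let $X(r,a)$ be the length of the longest increasing subsequence among the first $\lfloor a\nu(r)\rfloor$ visits of the walk to $[0,r)$. For large $r$ there are infinitely many visits, by recurrence.
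\end{notation}

\begin{notation}\label{N:limits}
From now on $K$ is a large integer, $R$ is large in terms of $K$, and all scales lie between $4^{-K}R$ and $4^KR$. A quantity is $o(1)$ if it tends to zero when first $R\to\infty$ and then $K\to\infty$. An event is \emph{negligible} if the upper limit of its probability as $R\to\infty$ is $O(K^{-p})$ for every $p$. Both notions are uniform in the scales, loads and starting points involved. A union of polynomially many (in $K$) negligible events is negligible. Set $b:=K^{30}$.
\end{notation}

Lemma~\ref{L:ascent} shows that if $s\ge br$, then
\begin{equation}\label{ascent}
G(s)\ge(1-K^{-1})\,s\,h(r)\quad\text{outside a negligible event,}
\end{equation}
and consequently
\begin{equation}\label{monotone}
h(s)\ge(1-2K^{-1})\,h(r).
\end{equation}

Put $\gamma_r(a):=\sup_z\E_z[X(r,a)]/r$. By the strong Markov property, the supremum may be restricted to $z\in[0,r)$. Let $g_r$ be the least nondecreasing concave function on $[0,\infty)$ that dominates $\gamma_r$ on $[0,K^{11}]$. Thus $g_r(a)$ is the supremum of $p\gamma_r(a')+(1-p)\gamma_r(a'')$ over $p\in[0,1]$ and $a',a''\in[0,K^{11}]$ with $pa'+(1-p)a''\le a$. We have
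\begin{equation}\label{gbounds}
\tfrac12h(r)\le g_r(a)\le Cah(r)\quad(a\ge K^{1/6}),\qquad g_r(ta)\le tg_r(a)\quad(t\ge1).
\end{equation}
The last inequality is concavity, and the upper bound comes from Lemma~\ref{L:tails}. For the lower bound, the load of the ascent of height $r$ is tight, so $X(r,K^{1/6})\ge G(r)$ with probability $1-o(1)$, while $\|G(r)\|_2\le Crh(r)$.

In Lemmas~\ref{L:lower} and~\ref{L:upper} we apply Lemma~\ref{L:staircase} with $T=\exp(K^{1/100})$. Writing $\eta:=K^{-1/50}$, the error in \eqref{staircase} is then at most
\begin{equation}\label{error}
\eta\,\ell(I,J)+\eta\,a|J|\qquad\text{for any }a\ge K^{1/6}.
\end{equation}

\begin{lem}\label{L:lower}
Suppose that $br\le s\le b^3r$ and $K^{1/6}\le a\le K^{11}$. From any starting point, outside a negligible event,
\[
X(s,a)\ge(1-K^{-1/100})\,s\,g_r(a).
\]
\end{lem}

\begin{proof}
We may suppose that the walk starts in $J:=[0,s)$. Divide $J$ into $k:=\lfloor s/((1+\eta)r)\rfloor$ equal strips $J_1<\dots<J_k$ with lower endpoints $y_i$. There are $a_i\in[0,K^{11}]$ and $z_i\in[0,r)$ such that
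\[
\sum_ia_i\le(1-10\eta)ka,\qquad\sum_i\E_{z_i}[X(r,a_i)]\ge(1-C\eta)\,s\,g_r(a).
\]
Indeed, take a nearly optimal triple $(p,a',a'')$ for $g_r((1-10\eta)a)$. Use $a'$ for $\lfloor pk\rfloor$ indices, $a''$ for $\lfloor(1-p)k\rfloor$ indices, and $0$ for any remaining index. By \eqref{gbounds}, the rounding costs a fraction $O(K^{11}/k)$.

Perform the following stages in the order $i=1,\dots,k$. Wait until the walk is at a point $y$ of $W_i:=[y_i+z_i,y_i+z_i+\eta r)\subseteq J_i$. Then run it until it has made $\lfloor a_i\nu(r)\rfloor$ visits to $J_i':=[y-z_i,y-z_i+r)\subseteq J_i$, and let $Y_i$ be the length of the longest increasing subsequence among these visits. The $Y_i$ are independent, and $Y_i$ has the law of $X(r,a_i)$ under $\P_{z_i}$. By Lemma~\ref{L:tails} and \eqref{lowertail},
\[
\sum_iY_i\ge(1-C\eta)\,s\,g_r(a)
\]
except with probability at most $\exp(-c\eta^2k/K^{22})$. The $k$ subsequences concatenate.

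It remains to check that all stages are completed within the time interval $I$ that ends with visit number $\lfloor a\nu(s)\rfloor$ to $J$. By Lemmas~\ref{L:visits} and~\ref{L:staircase}, outside a negligible event $I\subseteq[0,T\nu(\eta r))$ and $\mathcal S(\eta r,T)$ occurs. Suppose that the stages are not completed within $I$. Then they divide $I$ into consecutive, possibly empty, intervals $I_i$.

Let $I_i^\circ$ be the waiting part of $I_i$, so that $\ell(I_i^\circ,W_i)=0$. Two applications of \eqref{staircase} with a single strip give first $\ell(I_i^\circ,J_i)\le2\eta a|J_i|$ and then $\ell(I_i^\circ,J_i')\le5\eta a|J_i|$. Therefore
\[
\sum_i\ell(I_i,J_i')\le r\sum_ia_i+5\eta as\le(1-5\eta)as.
\]
But \eqref{staircase} bounds the left side below by $(1-\eta)\ell(I,J)-\eta as\ge(1-3\eta)as$, a contradiction.
\end{proof}

We now select a scale at which neither \eqref{monotone} nor Lemma~\ref{L:lower} loses anything.

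\begin{lem}\label{L:scale}
There is $\rho=\rho(K,R)$, with $2^{-K}R\le\rho$ and $b^4\rho\le2^{-K/2}R$, such that
\begin{itemize}
\item[(i)] $h(r)=(1+O(K^{-1/2}))h(\rho)$ for $\rho\le r\le b^4\rho$;
\item[(ii)] $g_{b\rho}(a)\le(1+o(1))g_\rho(a)$ for $K^{1/6}\le a\le K^{11}$.
\end{itemize}
\end{lem}

\begin{proof}
Put $n_0:=\lceil(\log K)^3\rceil$ and $\rho_j:=2^{-K}Rb^{(n_0+10)j}$ for $0\le j\le\lceil K^{3/4}\rceil$. All these scales are below $2^{-K/2}R$. By \eqref{monotone} and Lemma~\ref{L:cover}(iii), $h(\rho_j)\le2K^{14}h(\rho_0)$ for every $j$. Hence $h(\rho_{j+1})\le(1+K^{-1/2})h(\rho_j)$ for some $j$. By \eqref{monotone} again, $h=(1+O(K^{-1/2}))h(\rho_j)$ throughout $[b\rho_j,\rho_{j+1}/b]$.

For this $j$ and $1\le i\le n_0+1$, set $s_i:=b^i\rho_j$ and
\[
\Psi_i:=\int_{K^{1/6}}^{K^{11}}\log g_{s_i}(a)\,\frac{da}a.
\]
By \eqref{gbounds}, $\Psi_{n_0+1}-\Psi_1\le C(\log K)^2$. So $\Psi_{i+1}-\Psi_i\le C/\log K$ for some $i\le n_0$. Take $\rho:=s_i$, for which (i) holds.

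Regard $D:=\log(g_{b\rho}/g_\rho)+3K^{-1/100}$ as a function of $\log a$ on the range of integration. It is nonnegative by Lemma~\ref{L:lower}, it is $1$-Lipschitz by \eqref{gbounds}, and its integral is $o(1)$. Its supremum is therefore $o(1)$, which is (ii).
\end{proof}

\begin{notation}
Fix such a $\rho$, and put $g:=g_\rho$, $h_*:=h(\rho)$ and $w:=b\rho$.
\end{notation}

Lemma~\ref{L:lower} bounds $X(w,a)$ from below, and Lemma~\ref{L:scale}(ii) gives a matching upper bound on its mean. Hence, uniformly in $z$ and in $K^{1/6}\le a\le K^{11}$,
\begin{equation}\label{weak}
\E_z\Big|\frac{X(w,a)}{w\,g(a)}-1\Big|=o(1).
\end{equation}

The next lemma says that a box of moderate load is no better than a single ascent.

\begin{lem}\label{L:small}
We have $g(2K^{1/4})\le(1+o(1))h_*$.
\end{lem}

\begin{proof}
Put $H:=K^{1/3}$ and $\Delta:=G(Hw)/(wh_*)-H$. Lemma~\ref{L:scale}(i) gives $\E[\Delta]=o(1)$, and \eqref{ascent} gives $\E[\Delta^-]=o(1)$. Thus $\E|\Delta|=o(1)$.

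The time that $B$ spends in $[0,1]$ before hitting $H$, divided by $H$, converges in law as $H\to\infty$ to a positive random variable. So, with probability $1-o(1)$, the walk completes $\lfloor2K^{1/4}\nu(w)\rfloor$ visits to $[0,w)$ before $\tau_{Hw}$. After the last of them, wait until the walk is at least $w$. The overshoot is at most $w/K$ with probability $1-o(1)$. From there take an ascent of height $(H-1-K^{-1})w$. By Lemma~\ref{L:lower} and \eqref{ascent}, with probability $1-o(1)$,
\[
G(Hw)\ge(1-o(1))\,w\,g(2K^{1/4})+(H-1-o(1))\,wh_*.
\]
Comparing this with $\E|\Delta|=o(1)$ proves the lemma.
\end{proof}

An optimal staircase seeks out exceptional boxes, so \eqref{weak} is too weak to be applied along it. At a somewhat larger scale the estimate improves.

\begin{lem}\label{L:upper}
Fix $\eps>0$. Suppose that $b^2\rho\le r\le b^3\rho$ and $K^{1/5}\le a\le2K^{10}$. From any starting point, outside a negligible event,
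\[
X(r,a)\le(1+\eps)\,r\,g(a).
\]
\end{lem}

\begin{proof}
Fix a small $\delta$ with $1/\delta\in\mathbb N$. Let $\psi_0\ge g$ be an affine function with nonnegative coefficients and $\psi_0(a)=g(a)$, and put
\[
\psi(x):=\psi_0(x)+3\delta g(a)(1+x/a).
\]
Then $(1+\delta)g(x+\delta a)\le\psi(x)$ for $x\ge0$. Applying \eqref{weak} at the loads $j\delta a$, $1\le j\le\delta^{-3}$, gives
\[
q:=\sup_z\P_z\{X(w,x)>w\psi(x)\text{ for some }x\le a/\delta^2\}=o(1).
\]

We may suppose that the walk starts in $[0,r)$. Cover $[0,r)$ by the $k:=\lceil r/w\rceil\ge b$ strips $J_i:=[(i-1)w,iw)$. Put $u:=\lceil\delta wg(a)\rceil$, which is at most $2\delta wg(a)$ for large $R$.

A \emph{task} consists of a strip and a target $ju$ with $1\le j\le\delta^{-2}$. To perform it, run the walk until the path since the start of the task first contains an increasing subsequence of length $ju$ in that strip. The \emph{cost} $x$ of the task is the load of the resulting box. A completed task is \emph{lucky} if $ju>w\psi(x)$. Since $ju\le2wg(a)/\delta$, a lucky task has $x\le a/\delta^2$. Thus a task begun at a stopping time is lucky with conditional probability at most $q$.

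A \emph{list} is a vector $(n_1,\dots,n_k)$ of nonnegative integers with $\sum n_i\le2k/\delta$. Split each $n_iu$, by a fixed rule, into the targets of $\lceil\delta^2n_i\rceil$ tasks in $J_i$. Perform all these tasks one after another, in the order of the strips. There are at most $(1+2\delta)k$ of them, and there are at most $2^{k+2k/\delta}$ lists. The probability that some list has $\delta^2k$ or more lucky tasks is at most
\[
2^{k+2k/\delta}\,2^{2k}\,q^{\delta^2k}\le2^{-k}
\]
for large $K$. Discard this event. Let $I$ be the time interval ending with visit number $\lfloor a\nu(r)\rfloor$ to $[0,r)$. Discard also the negligible event that $I\not\subseteq[0,T\nu(w))$ or $\mathcal S(w,T)$ fails.

Consider an increasing subsequence in $I\times[0,r)$ of length $\Lambda\le2kwg(a)$, with $\Lambda_i$ terms in $J_i$. Take the list $n_i:=\lfloor\Lambda_i/u\rfloor$. By induction, each of its tasks ends no later than the corresponding group of terms of the subsequence, so all of them end within $I$. By \eqref{staircase} and \eqref{error}, their costs satisfy
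\[
w\sum x\le(1+\eta)\,\ell(I,[0,kw))+\eta akw\le(1+\delta)akw,
\]
where the second inequality uses \eqref{staircase} for $[0,r)\subseteq[0,kw)$. Counting separately the terms lost in rounding, the lucky tasks and the other tasks, we find
\[
\Lambda\le ku+\delta^2k\cdot\frac{2wg(a)}\delta+(1+2\delta)kw\,\psi(a)\le(1+C\delta)\,kw\,g(a).
\]
The right side is less than $2kwg(a)-1$. So no increasing subsequence is longer than $2kwg(a)$, and the bound applies to all of them. Finally $kw=(1+o(1))r$, and we choose $\delta$ small in terms of $\eps$.
\end{proof}

\begin{defn}\label{D:irregular}
Fix $\eps\in(0,\frac12)$ and put $\varphi(a):=g(a+K^{1/5})$. This function is concave and nondecreasing. An \emph{$r$-box} is a box $I\times J$ with $J=[xr,(x+1)r)$ for some $x\in\mathbb Z$ and with load $a\le K^{10}$. It is \emph{crossed} if there are $i<j$ in $I$ with $S_i\le xr+r/K$ and $S_j\ge(x+1)r-r/K$. It is \emph{irregular} if either
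\begin{itemize}
\item $L(I,J)>(1+\eps)r\varphi(a)$, or
\item $L(I,J)<(1-\eps)r\varphi(a)$, and the box is crossed or has $a\ge K^{1/4}$.
\end{itemize}
A \emph{chain} is a sequence of $r$-boxes with disjoint, increasing time intervals and nondecreasing $x$.
\end{defn}

\begin{prop}\label{P:regular}
Let $b^2\rho\le r\le b^3\rho$. With probability $1-o(1)$, every chain of $r$-boxes within the time interval $[0,K\nu(R))$ contains at most $K^{-26}R/r$ irregular boxes.
\end{prop}

\begin{proof}
We first show that, from any starting point, with probability $1-o(1)$ there is no irregular box within $[0,K^{100}\nu(r))$. Use the time grid of mesh $\lceil\nu(r)/K\rceil$. With probability $1-o(1)$ the walk stays within $K^{51}r$ of its starting point and oscillates by at most $K^{-1/4}r$ between grid times. Only polynomially many strips and grid times are then relevant. For all of them, and all integer loads in $[K^{1/5},2K^{10}]$, apply Lemma~\ref{L:lower} with smaller scale $\rho$ and Lemma~\ref{L:upper} with $\eps/2$.

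Moving the start of a box to a neighboring grid time changes its load by at most $1$. Hence every $r$-box satisfies
\[
L(I,J)\le(1+\eps/2)\,r\,g(a+K^{1/5}+2)\le(1+\eps)r\varphi(a),
\]
and every $r$-box with $a\ge K^{1/4}$ satisfies
\[
L(I,J)\ge(1-o(1))\,r\,g(a-2)\ge(1-\eps)r\varphi(a).
\]
By Remark~\ref{R:basic}(ii), a crossed box contains an ascent of height $(1-\eps/2)r$ from a grid time. Outside a negligible event, \eqref{ascent} shows that all such ascents have yield at least $(1-K^{-1})(1-\eps/2)rh_*$. When $a<K^{1/4}$ this exceeds $(1-\eps)r\varphi(a)$, by Lemma~\ref{L:small}. The claim follows.

Now divide $[0,K\nu(R))$ into blocks of length $\nu(K^{40}r)\le K^{100}\nu(r)$. There are at most $5^K$ of them. Whether a box is irregular depends only on the path during its time interval. Restart the walk each time an irregular box is first completed. The strong Markov property then bounds by $2^{-K^2}$ the probability that a given block contains $K^2$ irregular boxes with disjoint time intervals. So we may suppose that no block does, and also that all steps are smaller than $r/2$.

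Given a chain, shrink the time interval of each irregular box to the smallest interval containing those of its times at which the walk is within distance $r$ of its strip. This changes neither $L$ nor the load, and a crossed box remains crossed. The initial times of the shrunken boxes form a $3r$-increasing set in the sense of Lemma~\ref{L:cover}. By part (i) of that lemma, at scale $K^{40}r$, they lie in at most $K^{-29}R/r$ blocks. At most $K^2$ of the boxes begin in any one block, since only one of them can extend beyond it.
\end{proof}

\section{The yield of an ascent}\label{S:slow}

\begin{thm}\label{T:slow}
For every $t>0$, $h(tR)/h(R)\to1$ as $R\to\infty$.
\end{thm}

\begin{proof}
Fix $t>0$ and $\eps\in(0,\frac12)$, and use the objects of Section~\ref{S:boxes}. Choose a power of two $m$ such that both $r:=R/m$ and $tr$ lie in $[b^2\rho,b^3\rho]$. Construct two copies $S,S'$ of the walk so that their rescalings in \eqref{donsker}, at the scales $R$ and $tR$ respectively, approach the same Brownian path. By Remark~\ref{R:basic}(i), the rescaled paths and occupation times are uniformly close as $R\to\infty$.

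We work on an event of probability $1-o(1)$ on which, in addition,
\begin{itemize}
\item $\tau_R\le\sqrt K\,\nu(R)$, and the steps of $S$ up to $\tau_R$ are smaller than $r/K^2$;
\item $\mathcal S(r,5^K)$ and the conclusion of Lemma~\ref{L:cover}(ii) hold for $S$;
\item the conclusion of Proposition~\ref{P:regular} holds for $S$ at scale $r$, and for $S'$ at scale $tr$.
\end{itemize}

\emph{The staircase.} Take an increasing subsequence of $S$ that realizes $G(R)$. Put $J_x:=[xr,(x+1)r)$ for $0\le x<m$, and $i_0:=0$. Let $i_{x+1}$ be the first time, later than $i_x$ and than all terms of the subsequence in $J_x$, at which $S\ge(x+1)r$. Then $i_m=\tau_R$, the terms in $J_x$ occur during $I_x:=[i_x,i_{x+1})$, and
\begin{equation}\label{corners}
xr\le S_{i_x}\le xr+r/K^2.
\end{equation}
Write $a_x:=a(I_x,J_x)$. By \eqref{staircase}, $\sum_xa_x\le K^8m$.

Some loads may be too large for Proposition~\ref{P:regular}, so we make a Calder\'on--Zygmund decomposition. Call a dyadic interval $D\subseteq\{0,\dots,m-1\}$ \emph{heavy} if it is maximal among those on which the mean $\bar a_D$ of the $a_x$ exceeds $K^9$. Heavy intervals are disjoint. Each has a dyadic parent with mean at most $K^9$, so $\bar a_D\le2K^9$. Call the remaining indices \emph{light}; they have $a_x\le K^9$. Put
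\[
\Phi:=\sum_{x\text{ light}}\varphi(a_x)+\sum_{D\text{ heavy}}|D|\,\varphi(\bar a_D).
\]

\emph{An upper bound for $S$.} Cut each box $I_x\times J_x$ in time into at most $1+2a_x/K^{10}$ pieces with loads at most $K^{10}$, leaving the light boxes whole. The pieces form a chain. A heavy interval $D$ produces between $|D|$ and $(1+4/K)|D|$ pieces. By concavity and monotonicity, the sum of $\varphi$ over their loads is at most $(1+4/K)|D|\varphi(\bar a_D)$. At most $K^{-26}m$ pieces are irregular, and each of these contributes at most $K^{14}rh(r)\le2K^{14}rh(R)$ terms. Therefore
\begin{equation}\label{up}
G(R)\le(1+\eps)(1+o(1))\,r\Phi+o(1)Rh(R).
\end{equation}

\emph{Spreading the heavy loads.} For a heavy $D$, redivide the time interval $\bigcup_{x\in D}I_x$ as follows. Take the indices $x\in D$ in order, and let the new $I_x$ last until $S$ has made $\lfloor(1-\eps)\bar a_D\nu(r)\rfloor$ visits to $J_x$.

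There is enough time for this. Otherwise we would have two divisions of the same box into $|D|$ steps, with $\sum\ell(I_x,J_x)$ equal to $\bar a_Dr|D|$ for one and at most $(1-\eps)\bar a_Dr|D|$ for the other. By \eqref{staircase}, both sums differ from a common number $\ell$ by at most $CK^{-2}\ell+CK^7r|D|$. This is impossible, since $\bar a_D>K^9$.

\emph{A lower bound for $S'$.} Transfer the light boxes and the new heavy boxes to $S'$, multiplying times by $\nu(tR)/\nu(R)$ and heights by $t$. For large $R$ each load changes by at most $1$, which changes $\varphi$ by a factor $1+o(1)$. By \eqref{corners}, the transferred light boxes are crossed. The others have load greater than $K^{1/4}$.

These boxes form a chain that uses each strip once, so their increasing subsequences concatenate. The chain ends before $S'$ reaches $(1+\eps)tR$. Omit the irregular boxes, noting that $\varphi\le CK^{10}h(R)$ on $[0,K^{10}]$ and that $\varphi((1-\eps)a)\ge(1-\eps)\varphi(a)$. With $G'$ denoting yields for $S'$, we get
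\begin{equation}\label{down}
G'((1+\eps)tR)\ge(1-\eps)^2(1-o(1))\,tr\Phi-o(1)Rh(R).
\end{equation}

\emph{Conclusion.} By \eqref{up} and \eqref{down}, with probability $1-o(1)$,
\[
G(R)\le(1+C\eps)\,t^{-1}G'((1+\eps)tR)+o(1)Rh(R).
\]
Since $\|G(R)\|_2\le CRh(R)$, the exceptional event contributes $o(1)Rh(R)$ to $\E[G(R)]$. Take expectations, and let $R\to\infty$ and then $K\to\infty$. This gives
\[
\limsup_{R\to\infty}\frac{h(R)}{h((1+\eps)tR)}\le1+C\eps.
\]
Replace $t$ by $t/(1+\eps)$ and let $\eps\to0$ to obtain $\limsup h(R)/h(tR)\le1$. The same bound with $1/t$ in place of $t$ completes the proof.
\end{proof}

\section{General facts about occupation times}\label{S:occupation}

We use Notation~\ref{N:load}.

\begin{lem}\label{L:visits}
For $T\ge1$,
\[
\limsup_{r\to\infty}\ \sup_{z\in[0,r)}\P_z\big\{a([0,T\nu(r)),[0,r))<T^{1/4}\big\}\le CT^{-1/4}.
\]
\end{lem}

\begin{proof}
The strip contains an open interval of length $r/2$ with endpoint $z$. So it suffices to bound the probability that $B$ spends time at most $T^{1/4}$ in $[0,\frac12]$ before time $T$. The time needed for $k$ successive crossings of this interval has the law of the hitting time of $k/2$, and exceeds $T$ with probability at most $k/\sqrt T$. The times spent in the interval during the crossings are independent and identically distributed, with positive mean and finite variance. Take $k$ to be a large multiple of $T^{1/4}$ and use Chebyshev's inequality.
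\end{proof}

The next lemma says that all staircases through a box of large load collect about the same local time. Multiscale estimates for Brownian local time along other families of curves go back to Bass and Burdzy \cite{BB}.

\begin{lem}\label{L:staircase}
Let $\mathcal S(r,T)$ be the event that
\begin{equation}\label{staircase}
\Big|\sum_{i=1}^k\ell(I_i,J_i')-\ell(I,J)\Big|\le(\log T)^{-2}\,\ell(I,J)+(\log T)^7|J|
\end{equation}
whenever $k\ge1$ and
\begin{itemize}
\item $I\subseteq[0,T\nu(r))$ is divided into consecutive, possibly empty, intervals $I_1,\dots,I_k$;
\item $J$, with $|J|\le Tr$, is divided into consecutive equal intervals $J_1,\dots,J_k$;
\item $J_i'\subseteq J_i$ are intervals of length at least $r$.
\end{itemize}
The probability of this event does not depend on the starting point, and for every $p$, $\limsup_{r\to\infty}\P(\mathcal S(r,T)^c)=O(T^{-p})$ as $T\to\infty$.
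\end{lem}

\begin{proof}
The event is invariant under translation of the walk. Since $k\le T$, Remark~\ref{R:basic}(i) reduces the lemma to proving \eqref{staircase} for $B$, with half the stated error, with $r=1$ and $\ell(I,J)=|J|^{-1}\Leb\{t\in I:B_t\in J\}$.

Put $\theta:=\frac1{10}(\log T)^{-3}$. We first show that, except with probability $O(T^{-p})$,
\begin{equation}\label{pair}
|\ell(I,J')-\ell(I,J)|\le\theta\,\ell(I,J)+C(\log T)^5|J|
\end{equation}
for all $I\subseteq[0,T]$ and $J'\subseteq J$ with $1\le|J'|\le|J|\le T$.

Fix $s$, $J$ and $J'$. Let $f''=\mathbf 1_{J'}/|J'|-\mathbf 1_J/|J|$, with $f'=0$ off $J$, so that $|f'|\le1$. For $I=[s,t]$, It\^o's formula gives
\[
\tfrac12\big(\ell(I,J')-\ell(I,J)\big)=f(B_t)-f(B_s)-M_t,\qquad M_t:=\int_s^tf'(B_u)\,dB_u.
\]
Here $|f(B_t)-f(B_s)|\le|J|$ and $\langle M\rangle_t\le|J|\,\ell(I,J)$. The exponential martingale inequality, with parameter $\theta/|J|$, shows that
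\[
|M_t|\le\tfrac12\theta\,\ell(I,J)+|J|(\log T)^2/\theta\quad\text{for all }t\ge s,
\]
except with probability $2\exp(-(\log T)^2)$. Take a union bound over integers $s\le T$ and over intervals with endpoints in $T^{-1}\mathbb Z\cap[-3T,3T]$.

The maximum of $|B|$ and the maximal local time on $[0,1]$ have moments of all orders \cite[Chapter XI]{RY}. By scaling, the corresponding quantities on $[0,T]$ are both at most $T$, except with probability $O(T^{-p})$. On that event, rounding $s$ and the endpoints of $J$ and $J'$ changes each $\ell$ by $O(1)$, and intervals $J$ that miss $[-T,T]$ are trivial. This proves \eqref{pair}.

Now bisect the index set $\{1,\dots,k\}$ repeatedly until only singletons remain. Each group of indices defines a box, namely the union of its $I_i$ times the union of its $J_i$. Let $\Sigma_j$ be the sum of $\ell$ over the boxes after $j$ rounds. In one final round, replace each $J_i$ by $J_i'$. As $\ell$ is additive in time, \eqref{pair} gives
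\[
|\Sigma_{j+1}-\Sigma_j|\le\theta\,\Sigma_j+C(\log T)^5|J|.
\]
There are $d\le\log_2T+2$ rounds. Hence $|\Sigma_d-\Sigma_0|\le2d\theta\,\Sigma_0+C(\log T)^6|J|$, which suffices for large $T$.
\end{proof}

Call a set $A$ of times \emph{$r$-increasing} if $S_i\le S_j+r$ for all $i<j$ in $A$. Counting the time blocks met by an increasing set is the approach of \cite{ABP}. We use the conventions of Notation~\ref{N:limits}.

\begin{lem}\label{L:cover}
Let $2^{-K}R\le r\le R$.
\begin{itemize}
\item[(i)] With probability $1-o(1)$, every $r$-increasing subset of $[0,K\nu(R))$ meets at most $K^{11}R/r$ of the blocks $[j\nu(r),(j+1)\nu(r))$.
\item[(ii)] With probability $1-o(1)$, $L(I,J)\le K^{14}rh(r)$ whenever $I\subseteq[0,K\nu(R))$, $|J|=r$ and $a(I,J)\le K^{10}$.
\item[(iii)] We have $h(R)\le K^{14}h(r)$.
\end{itemize}
\end{lem}

\begin{proof}
Fewer than $5^K$ blocks meet $[0,K\nu(R))$. By \eqref{donsker} and Lemmas~\ref{L:staircase} and~\ref{L:tails}, with probability $1-o(1)$ the event $\mathcal S(r,5^K)$ occurs and, in each of these blocks, the walk stays in $(-KR,KR)$, oscillates by at most $Kr$, and has no increasing subsequence longer than $K^2rh(r)$.

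Let $|J|=r$, and let $\hat J$ be the concentric interval of length $3Kr$. By \eqref{staircase}, $\ell(I,\hat J)\le2\ell(I,J)+CK^8r$. A block in which the walk comes within $r$ of $J$ is spent entirely in $\hat J$. So the number of blocks in which this happens at a time belonging to $I$ is at most
\begin{equation}\label{blocks}
2+N(I,\hat J)/\nu(r)\le CK\,a(I,J)+CK^9.
\end{equation}
This proves (ii).

For (i), cover $(-KR,KR)$ by at most $3KR/r$ consecutive strips $J_x$ of height $r$. Along an $r$-increasing set $A$, the walk is within $r$ of its running maximum over $A$. Divide time into consecutive intervals $I_x$ so that this maximum lies in $J_x$ on $A\cap I_x$. By \eqref{staircase}, $\sum_xa(I_x,J_x)\le CK^8R/r$. Summing \eqref{blocks} over $x$ gives (i).

It follows that $L_{\nu(R)}\le K^{13}Rh(r)$ with probability at least $\frac12$. Lemma~\ref{L:tails} now gives (iii).
\end{proof}

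\section{Two regeneration lemmas}\label{S:regeneration}

Part (i) of the first lemma comes from the proof of \cite[Theorem 2.1]{ABP}.

\begin{lem}\label{L:tails}
\begin{itemize}
\item[(i)] For positive integers $j,k,n$, $\P\{L_n\ge jk\}\le\P\{L_n\ge k\}^j$. In particular $\P\{L_n\ge3j\lambda_n\}\le2^{-j}$, and $\lambda_n\le2k$ whenever $\P\{L_n\ge k\}\le\frac12$.
\item[(ii)] For all large $r$, all $z$ and all $a\ge0$, we have $c\lambda_{\nu(r)}\le rh(r)\le C\lambda_{\nu(r)}$ and
\[
\|G(r)\|_2\le Crh(r),\qquad\E_z[X(r,a)^2]^{1/2}\le C(1+a)rh(r).
\]
Moreover, $rh(r)\to\infty$.
\end{itemize}
\end{lem}

\begin{proof}
(i) Restart the walk each time the current piece of path first contains an increasing subsequence of length $k$. The durations of the pieces are independent and identically distributed. If $L_n\ge jk$, then the first $j$ of them are all at most $n$. The two consequences follow from Markov's inequality and from summing over $j$.

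(ii) Cover the visits to $[0,r)$ by successive blocks of $\nu(r)$ times, each starting at the first visit not yet covered. The longest increasing subsequences of the blocks are independent copies of $L_{\nu(r)}$. By \eqref{donsker}, given the past, each block reaches $[r,\infty)$ with probability at least $c$, and contains at least $c\nu(r)$ visits with probability at least $c$. The number of blocks needed is thus a stopping time with $L^2$ norm at most $C$ in the case of $G(r)$, and at most $C(1+a)$ in the case of $X(r,a)$. By (i) and Wald's identities, the $L^2$ norms of these two variables are at most $C\lambda_{\nu(r)}$ and $C(1+a)\lambda_{\nu(r)}$.

For the lower bound on $rh(r)$, let $n:=\lceil\nu(r)/k\rceil$ with $k$ a large constant. The $n$ positions starting at time $\tau_{r/2}$ all lie in $[0,r)$ with probability as close to one as we please. Since $\|L_n\|_2\le C\lambda_n$, the Cauchy--Schwarz inequality gives $\E[G(r)]\ge\lambda_n/2$. By subadditivity, $\lambda_n\ge\lambda_{\nu(r)}/k$. Finally $\lambda_n\to\infty$, because the walk has infinitely many records.
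\end{proof}

For independent nonnegative random variables $Y_i$ and $y>0$, the inequality $e^{-x}\le1-x+x^2/2$, $x\ge0$, yields the standard bound
\begin{equation}\label{lowertail}
\P\Big\{\sum_iY_i\le\sum_i\E[Y_i]-y\Big\}\le\exp\Big(-\frac{y^2}{2\sum_i\E[Y_i^2]}\Big).
\end{equation}

\begin{lem}\label{L:ascent}
Let $0<\delta<1$ and $4/\delta\le t\le T$. Then
\[
\P\{G(tr)<(1-\delta)\,tr\,h(r)\}\le\exp(-c\delta^2t)+e_T(r),
\]
where $e_T(r)\to0$ as $r\to\infty$ for each fixed $T$.
\end{lem}

\begin{proof}
Take $k:=\lfloor t\rfloor-1\ge(1-\delta/2)t$ ascents of height $r$, each starting when the previous one ends. Their yields are independent copies of $G(r)$, and their increasing subsequences concatenate. By \eqref{donsker}, the overshoots of the first $\lfloor T\rfloor$ such ascents sum to less than $r$, outside an event whose probability $e_T(r)$ tends to zero. Off that event, all $k$ ascents lie within the ascent of height $tr$ from time $0$. Now apply \eqref{lowertail} and Lemma~\ref{L:tails}(ii).
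\end{proof}

\end{document}
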